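# The Cartan determinant conjecture in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-dimensional algebra of finite global dimension over an algebraically closed field of characteristic zero has Cartan determinant 1. The proof uses torsion invariants of cyclic tensor powers of the minimal bimodule resolution. By duality, these invariants are essentially roots of unity. Over a 2-adic field, their symbols in $K_2$ are periodic. Together, the two facts exclude the determinant $-1$.

*2020 Mathematics Subject Classification.* Primary 16E10, 16G10. Secondary 16E40, 19D55.

---

In this paper, $A$ is a finite-dimensional algebra over a field $k$, with radical $J$. We assume that $A$ is *split*, that is, $A/J$ is a product of matrix algebras over $k$. This is automatic if $k$ is algebraically closed. Up to Morita equivalence, $A=S\oplus J$, where $S=k^n$ is spanned by primitive idempotents $e_1,\dots,e_n$. The *Cartan matrix* is $C=(\dim e_jAe_l)$, and we put $\varepsilon=\det C$.

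For a Nakayama algebra, the lengths of the projective modules control the homological behaviour. Ringel's resolution quiver [R] extracts the Gorenstein projective modules from them, and the global dimension is finite if and only if $\varepsilon=1$ (see [BFVZ] and [Sh]). How much of this numerical control survives for arbitrary algebras? Eilenberg [E] showed in 1954 that finite global dimension implies $\varepsilon=\pm1$. The *Cartan determinant conjecture* asserts that $\varepsilon=1$.

The conjecture is known for global dimension two [Z], for positively graded algebras [Wi] and for quasi-hereditary algebras [BF]. It was recently proved for representation-finite algebras [En], [CG]. The general case is described as open in [LSZ].

**Theorem.** *Let $A$ be a split algebra of finite global dimension over a field of characteristic zero. Then $\det C=1$.*

**Corollary.** *For each $d$, there are only finitely many primes $p$ such that some split algebra of dimension at most $d$ in characteristic $p$ has finite global dimension and Cartan determinant $-1$.*

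We do not settle the conjecture in a given positive characteristic, nor for non-split algebras.

From now on, $A$ has finite global dimension and $k$ has characteristic zero. Let $P$ be the minimal projective bimodule resolution of $A$. Then $H=S\otimes_AP$ resolves the right module $S$, and $A\otimes_SH$ has the same terms as $P$. We obtain one graded bimodule $R$ with two differentials:
$$R^{(0)}=A\otimes_SH,\qquad R^{(1)}=P.$$
For $i\ge1$, consider the *cyclic tensor power*
$$N_i(R)=(R\otimes_A\cdots\otimes_AR)\otimes_{A^e}A\qquad(i\text{ factors}).$$
It carries the rotation $\varrho$, which moves the last factor to the front with the Koszul sign. For either differential, the homology is $k^n$ with basis $e_1,\dots,e_n$, and $\varrho$ acts trivially on it.

For $\zeta^i=1$, the $\zeta$-eigenspace of $\varrho$ therefore has two Reidemeister torsions. Their quotient is a number $t_i(\zeta)\in k(\zeta)^\times$; its sign is fixed in section 2. Put $t_i^-(\zeta)=t_i(\zeta^{-1})$.

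**Proposition 1.** *If $\zeta\ne1$, then $t_i(\zeta)$ is a root of unity. If $4$ divides $i$, then $t_i(1)=\omega\lambda^{i/4}$ with $\omega,\lambda\in k^\times$ and $\omega$ a root of unity.*

Let $F$ be a finite extension of $\mathbb Q_2$, with ring of integers $\mathfrak o$. Fix $x_0$ in the maximal ideal of $\mathfrak o$ and an integer $s\ge1$. In section 2 we attach to functions such as $t_i$ a symbol $\sigma(t_i)\in K_2(F)/2^s$. It collects the Steinberg symbols $\{1-x_0\zeta,\ t_i(\zeta)\}$.

**Proposition 2.** *Let $k=F$. There is $M\ge1$ such that, for all positive multiples $i$ of $M$,*
$$\sigma(t_i)=0\qquad\text{and}\qquad\sigma(t_i^-)=\{1-x_0,\varepsilon\}.$$

To prove the theorem, we apply the second formula to $A$ and the first to a Galois conjugate of $A$. By Proposition 1, the two left hand sides cancel.

**An example.** Let $A$ be the Nakayama algebra with Kupisch series $(3,2)$, given by arrows $a\colon1\to2$ and $b\colon2\to1$ with $ab=0$. The bimodule $R$ is generated by $[e_1],[e_2]$ in degree 0, by $[a],[b]$ in degree 1 and by $[ab]$ in degree 2. The differential of $R^{(1)}$ is
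$$[a]\mapsto a[e_1]-[e_2]a,\qquad[b]\mapsto b[e_2]-[e_1]b,\qquad[ab]\mapsto a[b]+[a]b.$$
For $R^{(0)}$, delete the terms with an arrow on the left. The complex $N_1(R)$ has dimensions $3,2,1$. Both differentials send $[b]a$ to $-[e_1]ba$, and they send $[ab]$ to $[a]b$ and to $[a]b+[b]a$, respectively. So the two torsions agree.

**Sources of the methods.** Igusa [I] related Cartan determinants of graded algebras to cyclic homology. Complexes with two differentials were introduced into $K$-theory by Grayson [Gr]. Our endomorphisms of Hochschild complexes are bicategorical traces [PS], [CP], and the weight truncation in section 4 is modelled on [LM]. The use of $K(1)$-localization to discard bad reduction rests on [BCM] and was suggested by the refined Hochschild homology of Efimov and Scholze (see [MW]). The algebra of Lemma 6 is Auslander's [A], in the filtered form of [KL].

## 1. Notation

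We write the derived tensor product of bimodules as juxtaposition, and $\mathrm{HH}(M)=M\otimes^{\mathbf L}_{B^e}B$ for a complex $M$ of $B$-bimodules. If $X$ is a complex of $B$-$B'$-bimodules and $Y$ one of $B'$-$B$-bimodules, there is the *cyclic isomorphism* $\mathrm{HH}(XY)\cong\mathrm{HH}(YX)$.

Suppose that $X$ is perfect as a left module. Its adjoint $X^\vee=\mathrm{RHom}_B(X,B)$ comes with a unit $\eta\colon B'\to X^\vee X$ and a counit $XX^\vee\to B$. They give a map
$$X_*\colon\mathrm{HH}(B')\to\mathrm{HH}(X^\vee X)\cong\mathrm{HH}(XX^\vee)\to\mathrm{HH}(B).$$
It sends the class of an idempotent $e$ to the Euler class (the Hattori–Stallings rank) of $Xe$.

If $B$ is split, basic and of finite global dimension, then $\mathrm{HH}(B)$ is concentrated in degree zero, and the primitive idempotents form a basis [K].

Categories of complexes are regarded as stable $\infty$-categories, and $K$ denotes non-connective $K$-theory. A natural automorphism of an exact functor $\mathcal D\to\mathcal D'$ induces a map $K(\mathcal D)\to\Omega K(\mathcal D')$.

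## 2. Binary complexes and their torsion

A *binary complex* $W$ is a bounded graded object with two differentials $d_0,d_1$. We write $W^{(\nu)}=(W,d_\nu)$.

Take two copies $L_0,L_1$ of the projective line over the base ring, with coordinates $z,z'$. The point $z'=0$ of $L_\nu$ is the *end* $p_\nu$. The point $z=0$ is the *centre* $o$, regarded as common to both lines. We trivialize $\mathcal O(1)$ by $z$ at the ends and by $z'$ at the centre. The letter $Z$ stands for any of these five schemes.

Suppose given categories $\mathcal D(Z)$ with restriction functors. A *family* is a pair of objects on $L_0$ and $L_1$, with an isomorphism of their restrictions to $o$. A binary complex $W$ gives a family: on $L_\nu$ take the terms $W_q\otimes\mathcal O(-q)$ and the differential $zd_\nu$. Its restriction to $p_\nu$ is $W^{(\nu)}$.

Let $K^{\rm rel}(\mathcal D)$ be the fibre of
$$K(\mathcal D(L_0))\oplus K(\mathcal D(L_1))\longrightarrow K(\mathcal D(o))\oplus K(\mathcal D(p_0))\oplus K(\mathcal D(p_1)),$$
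where the first component is the difference of the restrictions. We use the same notation for other invariants.

Two families $V,V'$, together with isomorphisms $\alpha=(\alpha_0,\alpha_1)$ between their ends, define a class $[V,V',\alpha]\in\pi_0K^{\rm rel}(\mathcal D)$. These classes add under composition. They vanish if $\alpha$ comes from an isomorphism of families.

Let $\mathrm{End}(Z)$ be the category of perfect complexes on $Z$ with an endomorphism $f$. For a point with coordinate ring $k$, we write $\mathrm{End}(k)$. By the projective bundle formula, $K(\mathrm{End}(L_\nu))$ is the sum of two copies of $K(\mathrm{End}(k))$, given by $\mathcal O$ and $\mathcal O(-1)$. Our trivializations thus give a homotopy between the restrictions to $o$ and to $p_\nu$. Using this same homotopy on both lines, we obtain a map
$$\partial\colon K^{\rm rel}(\mathrm{End})\to\Omega K(\mathrm{End}(k)).$$
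The construction works over any base ring. It is natural in the invariant, for all invariants satisfying the projective bundle formula. We write $\langle V,V',\alpha\rangle=\partial[V,V',\alpha]$.

Over a field $k$, dévissage identifies $K_1(\mathrm{End}(k))$ with the group of finitely supported Galois equivariant functions $t\colon\bar k\to\bar k^\times$. The argument of $t$ is the eigenvalue of $f$. This description is compatible with field extensions.

Suppose that $V,V'$ come from binary complexes $W,W'$ with endomorphisms. Filter by degree. The graded pieces are the same on both lines, so the two homotopies cancel. It follows that, up to sign and a universal inversion, $\langle V,V',\alpha\rangle(\lambda)$ is obtained by comparing through $\alpha$ the isomorphism
$$\det H(W^{(0)}_\lambda)\cong\det W_\lambda\cong\det H(W^{(1)}_\lambda)\tag{1}$$
with the corresponding one for $W'$. Here $W_\lambda$ is the generalized eigenspace.

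**The invariants $t_i$.** Let $R$ be a binary complex of finitely generated projective bimodules over a finite-dimensional algebra. A *splitting* of $R$ consists of the following data for $\nu=0,1$:

- a split basic algebra $B_\nu$ of finite global dimension with $n$ simple modules;
- bounded complexes $X_\nu,Y_\nu$ of finite-dimensional bimodules;
- isomorphisms $R^{(\nu)}\cong X_\nu Y_\nu$ and $\iota_\nu\colon Y_\nu X_\nu\cong B_\nu$ in the derived categories.

A splitting yields isomorphisms
$$\beta_i\colon N_i(R^{(\nu)})\cong\mathrm{HH}\big((Y_\nu X_\nu)^i\big)\cong\mathrm{HH}(B_\nu)=k^n,$$
under which $\varrho$ becomes the identity. We define
$$t_i=\big\langle(N_i(R),\varrho),\ (k^n,1),\ \beta_i\big\rangle.$$
For the complex $R$ of the introduction, we use
$$(B_0,X_0,Y_0)=(S,A,H),\qquad(B_1,X_1,Y_1)=(A,A,P).$$

**The symbol.** Let $k=F$, and consider the subcategory of $\mathrm{End}(F)$ where the eigenvalues on homology are integral over $\mathfrak o$. Its forgetful functor has the natural automorphism $1-x_0f$. This gives a homomorphism $\sigma$ from the functions supported on integral elements to $K_2(F)/2^s$.

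Dévissage gives the two properties that we need. A function supported at $0$ has symbol zero. A function supported at $1$, with value $\lambda$, has symbol $\pm\{1-x_0,\lambda\}$.

## 3. Duality

In this section we prove Proposition 1. Fix $i$ and $\zeta$. Let $\Gamma\subseteq k(\zeta)^\times$ be the group of roots of unity if $\zeta\neq1$. If $\zeta=1$, let $\Gamma$ be generated by the roots of unity and the $i$-th powers in $k^\times$. Since $-1\in\Gamma$, signs can be ignored.

Let $B$ be $A$ or $S$. A bounded complex $M$ of finitely generated projective $B$-bimodules is *neutral* if it acts as the identity on $K_0(B)$. As the Cartan matrix is unimodular, all neutral complexes have the same class in $K_0(B^e)$.

Let $\mathbb L(M)$ be the set of non-zero elements of $\det H(N_i(M)_\zeta)$, modulo $\Gamma$. A homotopy equivalence $M\to M'$ induces a bijection $\mathbb L(M)\to\mathbb L(M')$. By (1), so does a change of the differential.

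**Lemma 1.** *Any two neutral complexes are connected by homotopy equivalences and changes of the differential. The resulting bijection $\mathbb L(M)\to\mathbb L(M')$ does not depend on the choices.*

Proof. Since the classes agree, there are contractible complexes $Q,Q'$ of projective bimodules and an isomorphism $g\colon M\oplus Q\to M'\oplus Q'$ of graded bimodules. These define a bijection $\tau\colon\mathbb L(M)\to\mathbb L(M')$.

First we show that $\tau$ does not depend on $g$. Let $W$ be the graded bimodule $M\oplus Q$. Its automorphism group is generated by unipotent elements and by the maps which multiply one indecomposable summand by a scalar $\lambda$. Unipotent elements act on $N_i(W)_\zeta$ with determinant 1. A scaling $g_\lambda$ acts with alternating determinant $\lambda^{m(\zeta)}$ for some integer $m(\zeta)$.

Let $\Pi$ be the matrix by which the scaled summand acts on $K_0(B)$, including the sign of its degree. For $d=\gcd(r,i)$, the supertrace of $\varrho^rN_i(g_\lambda)$ is
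$$\operatorname{tr}\big((1+(\lambda^{i/d}-1)\Pi)^d\big).$$
Differentiating at $\lambda=1$ gives $\sum_\xi\xi^rm(\xi)=i\operatorname{tr}\Pi$ for all $r$, where $\xi$ runs over the $i$-th roots of unity. Hence $m(\xi)=0$ for $\xi\ne1$, and $m(1)=i\operatorname{tr}\Pi$. Thus $\lambda^{m(\zeta)}\in\Gamma$.

Next, $\tau$ is unchanged if the same contractible complex $Q''$ is added on both sides. The new summand of $N_i$ consists of the words containing a factor $Q''$. Filter it by the total degree of the other factors. The graded pieces are acyclic under the differential of $Q''$ alone, so its torsion does not depend on the other differential.

A contractible complex is determined up to isomorphism by its terms. It follows that $\tau$ does not depend on $Q,Q'$ and is transitive. By construction it agrees with changes of the differential. It also agrees with homotopy equivalences, since these become homotopic to isomorphisms after adding contractible summands. $\square$

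We identify all the sets $\mathbb L(M)$ and denote the result by $\mathbb L_B$. It is a torsor under $k(\zeta)^\times/\Gamma$.

Let $B,B'\in\{A,S\}$. Let $X,Y$ be bounded complexes of projective $B$-$B'$- and $B'$-$B$-bimodules which induce mutually inverse maps on $K_0$. The cyclic isomorphism $N_i(XY)\cong N_i(YX)$ gives a bijection $c(X,Y)\colon\mathbb L_B\to\mathbb L_{B'}$.

**Lemma 2.** *For fixed $B,B'$, any two of the bijections $c(X,Y)$ differ by a scalar whose square lies in $\Gamma$.*

Proof. The cyclic isomorphism is compatible with homotopy equivalences and with changes of the differential, in $X$ and in $Y$. Therefore $c(X,Y)$ depends only on the isomorphism $[X]\colon K_0(B')\to K_0(B)$.

It is also multiplicative. Indeed, moving $X_1X_2$ around the circle is the same as moving first $X_1$ and then $X_2$. So the possible ratios are values of a homomorphism $\mathrm{GL}_n(\mathbb Z)\to k(\zeta)^\times/\Gamma$. The abelianization of $\mathrm{GL}_n(\mathbb Z)$ has exponent 2. $\square$

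For a neutral complex $M$ over $A$, put $M^\dagger=PM^\vee$. It has projective terms. It is neutral, since on $K_0(A)$ it is adjoint to $M$ with respect to the Euler form.

**Lemma 3.** *There is a perfect pairing between the homologies of $N_i(M^\dagger)_\zeta$ and $N_i(M)_\zeta$. It induces a pairing*
$$(\ ,\ )\colon\mathbb L_A\times\mathbb L_A\to k(\zeta)^\times/\Gamma$$
*which is homogeneous of degree one in each variable.*

Proof. Let $U$ be a bimodule which is finitely generated projective on the left. The formula
$$(\phi,u)\mapsto\operatorname{tr}_k\big(A\to A,\ a\mapsto\phi(ua)\big)\tag{2}$$
defines a pairing of $\mathrm{HH}_0(U^\vee)$ with $\mathrm{HH}_0(U)$, natural in $U$. Applied to the terms of $M^i$, it gives a pairing of the complexes $N_i(M^\vee)$ and $N_i(M)$.

As a graded bimodule, write $M=A\otimes_SW$. Then $M^\vee=W^*\otimes_SA$. The two complexes are the cyclic tensor powers over $S$ of $W^*$ and of $W$, and (2) is their standard pairing, which reverses the order of the factors. Thus the pairing is perfect. Because of the reversal, $\varrho$ is adjoint to $\varrho$, so the two $\zeta$-eigenspaces are dual.

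The map $N_i(M^\dagger)\to N_i(M^\vee)$ is a quasi-isomorphism for every differential on $M$, including zero. Filtering its cone by the degree in $M^\vee$ shows that the torsion of the cone does not depend on this differential. Hence the pairing of determinants is compatible with changes of the differential. It is compatible with homotopy equivalences by naturality. Now apply Lemma 1. $\square$

**Proof of Proposition 1.** For $B=A$ or $S$, the $\zeta$-part of $N_i$ of a projective resolution of $B$ defines an element $\ell_B\in\mathbb L_B$. For $\zeta=1$ it is $e_1\wedge\dots\wedge e_n$. For $\zeta\ne1$ it is the canonical element in the determinant of an acyclic complex.

Put $\ell=c(A,H)^{-1}(\ell_S)$. By (1), we have $\ell=t_i(\zeta)^{\pm1}\ell_A$.

We claim that $(\ell_A,\ell_A)=1$. This is clear for $\zeta\neq1$. For $\zeta=1$, apply the naturality of (2) to $P^i\to A$. The pairing on homology then has the matrix $\big(\operatorname{tr}(a\mapsto e_jae_l)\big)=C$, and $\varepsilon=\pm1$ lies in $\Gamma$.

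Next, $(A\otimes_SH)^\dagger=X'Y'$, where $X'=PH^*$ and $Y'$ is the $S$-$A$-bimodule $A$. Here $Y'X'\cong H^*\cong S$. Put $\ell'=c(X',Y')^{-1}(\ell_S)$. The pairing of Lemma 3 is now the standard one between the cyclic tensor powers over $S$ of $H^*$ and $H$. Thus $(\ell',\ell)=1$.

By Lemma 2, $\ell'=u\ell$ with $u^2\in\Gamma$. Hence $u\,t_i(\zeta)^{\pm2}\in\Gamma$, and so $t_i(\zeta)^4\in\Gamma$. Both assertions follow. $\square$

## 4. Periodicity

Let $\Lambda$ be an $\mathfrak o$-algebra which is free of finite rank and perfect as a $\Lambda^e$-module. Then every $\Lambda$-module which is free of finite rank over $\mathfrak o$ is perfect. Let $R$ be a binary complex of finitely generated projective $\Lambda$-bimodules, and let $\mathcal R$ be its family.

On $\mathcal C(Z)=\mathrm{Perf}(\Lambda^e\otimes\mathcal O_Z)$ there are commuting endofunctors
$$\gamma E=E\mathcal R,\qquad\gamma'E=\mathcal R^\vee E,\qquad\Theta=\gamma\gamma'.$$
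The counit gives a natural map
$$\rho\colon\mathrm{HH}(\Theta E)\cong\mathrm{HH}(E\mathcal R\mathcal R^\vee)\to\mathrm{HH}(E).$$
Let $\mathcal E(Z)$ be the category of pairs $(E,\varphi)$ with $\varphi\colon E\to\Theta E$. The functors $\gamma,\gamma'$ act on it, and there is the functor
$$h\colon\mathcal E(Z)\to\mathrm{End}(Z),\qquad h(E,\varphi)=\big(\mathrm{HH}(E),\ \rho\circ\mathrm{HH}(\varphi)\big).$$
All these functors commute with restriction in $Z$. Let $\mathcal E[\frac12]$ be obtained by tensoring the morphisms with $F$, and put
$$\Psi=\sigma\partial h\colon\ \pi_0K^{\rm rel}(\mathcal E[\tfrac12])\to K_2(F)/2^s.$$

**Lemma 4 (Periodicity Lemma).** *For every $\xi\in\pi_0K^{\rm rel}(\mathcal E[\frac12])$ there are $a_0,M_0\ge1$ such that*
$$\Psi(\gamma^{a+M_0}\gamma'^{\,b}\xi)=\Psi(\gamma^a\gamma'^{\,b}\xi)\qquad\text{for all }a\ge a_0\text{ and }b\ge0.$$

Until the end of the proof, homotopy groups have coefficients in $\mathbb Z/2^s$. Let $v$ be a $v_1$-self-map of the Moore spectrum. A map is a $K(1)$-local equivalence if and only if it is an isomorphism on $v^{-1}\pi_*$ [B]. We use the following results.

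- **(A)** For a $\mathbb Z$-linear stable category $\mathcal D$, the map $v^{-1}K_*(\mathcal D)\to v^{-1}K_*(\mathcal D[\frac12])$ is an isomorphism [BCM, Theorem 1.1]. The case of categories follows from that of algebras by filtered colimits.
- **(B)** The map $K_2(F)/2^s\to v^{-1}K_*(F)$ is injective. This is part of the Lichtenbaum–Quillen theorem for $F$; see [CM, Theorem 1.2].
- **(C)** The group $K_q(\mathfrak o)$ is finite [W, VI.7], and it is the inverse limit of the groups $K_q(\mathfrak o/2^r)$ [HM, Theorem C].
- **(D)** For a nilpotent ideal in a ring, the cyclotomic trace identifies relative $K$-theory with relative $\mathrm{TC}$ [Mc].
- **(E)** For a non-negatively graded category, $\mathrm{THH}$ is a direct sum of weight pieces $\mathrm{THH}_w$, and the 2-primary Frobenius doubles the weight [AMMN, Appendix A]. For a $c$-connective cyclotomic spectrum $X$, the spectrum $\mathrm{TC}(X)$ is $(c-1)$-connective after 2-completion. If the Frobenius is zero, it is the 2-completion of $\Sigma X_{hS^1}$ [NS].

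Proof. *Step 1: lifting to $\mathfrak o$.* By (A), some $v^j\xi$ is the image of a class $\tilde\xi\in\pi_qK^{\rm rel}(\mathcal E)$. The endomorphism $1-x_0f$ is invertible on every perfect complex over $\mathfrak o$. So $\Psi$ has an integral version
$$\tilde\Psi\colon\pi_qK^{\rm rel}(\mathcal E)\xrightarrow{\ \partial h\ }K_{q+1}(\mathrm{End}(\mathfrak o))\to K_{q+2}(\mathfrak o).$$
The image of $\tilde\Psi(\gamma^a\gamma'^{\,b}\tilde\xi)$ in $K_{q+2}(F)$ is $v^j\Psi(\gamma^a\gamma'^{\,b}\xi)$.

An endomorphism of a finite group has eventually periodic powers. By (B), it therefore suffices to construct a finite group $G$ with an endomorphism $\gamma$, and a $\gamma$-equivariant homomorphism $\pi_qK^{\rm rel}(\mathcal E)\to G$ whose kernel is killed by $\tilde\Psi$.

*Step 2: the group $G$.* Let $\mathcal B(Z)$ be the graded category with the objects of $\mathcal C(Z)$, whose morphisms $E\to E'$ of weight $w\ge0$ are the morphisms $E\to\Theta^wE'$. In terms of algebras, it is the tensor algebra of the bimodule $\Theta$. For $m\ge1$, let $\mathcal B_m(Z)$ be its quotient by the weights greater than $m$. The forgetful functor $\mathcal E(Z)\to\mathcal B_m(Z)$ has the natural automorphism $1-\varphi$.

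By (E), the sum $\bigoplus_{w=1}^m\mathrm{THH}(\mathcal B)_w$ is a cyclotomic quotient of $\mathrm{THH}(\mathcal B_m)$. Let $T_m(\mathcal B)$ be its $\mathrm{TC}$. The automorphism and the cyclotomic trace give maps
$$K(\mathcal E(Z))\to\Omega T_m(\mathcal B(Z)).\tag{3}$$
These are natural for exact functors $U$ between pairs $(\mathcal C,\Theta)$, equipped with a transformation $U\Theta\to\Theta U$. In particular, they commute with restriction, with $\gamma$, and with $h$. For $h$, the target pair is $(\mathrm{Perf}(Z),\mathrm{id})$, whose graded category is obtained by adjoining a variable $x$ of weight one.

Put $G=\pi_{q+1}T_m^{\rm rel}(\mathcal B)$. We show that $G$ is finite. The category $\mathcal C(Z)$ is generated by $\Lambda^e$ if $Z$ is a point, and by $\Lambda^e\otimes(\mathcal O\oplus\mathcal O(1))$ if $Z$ is a line. By Morita invariance, we may replace $\mathcal B(Z)$ by the graded endomorphism ring of this generator. Each weight piece of this ring is a perfect complex over $\mathfrak o$, and the piece of weight zero is concentrated in degree zero.

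In the cyclic bar construction of weight $w$, at most $w$ factors have positive weight. So its terms are uniformly bounded below. They have finite homotopy groups modulo $2^s$, since $\mathfrak o/2$ is finite. Hence $\mathrm{THH}(\mathcal B(Z))_w$ is bounded below and has finite homotopy groups modulo $2^s$.

By (E), $T_m(\mathcal B(Z))$ has a finite filtration whose layers are the suspended homotopy orbits of these spectra. Thus $G$ is finite.

*Step 3: the choice of $m$.* By (C), choose $r$ such that $K_{q+2}(\mathfrak o)\to K_{q+2}(\mathfrak o/2^r)$ is injective. Choose $m'$ with $x_0^{m'}\in2^r\mathfrak o$. Using the automorphism $1-xf$ and the substitution $x\mapsto x_0$, we see that the map $K_{q+1}(\mathrm{End}(\mathfrak o))\to K_{q+2}(\mathfrak o/2^r)$ factors through
$$K_{q+2}\big(\mathfrak o[x]/x^{m'},(x)\big).\tag{4}$$
The weight $w$ part of the cyclic bar construction of $\mathfrak o[x]/x^{m'}$ vanishes in simplicial degrees below $w/m'-1$. By (D) and (E), the group (4) therefore embeds into $\pi_{q+2}T_m(\mathfrak o[x]/x^{m'})$ for large $m$. Fix such an $m\ge m'$.

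Let $y\in\pi_qK^{\rm rel}(\mathcal E)$ have image zero in $G$. The maps (3) commute with $h$ and $\partial$, so $\partial hy$ has image zero in $\pi_{q+2}T_m(\mathfrak o[x])$. It then has image zero in (4), and hence in $K_{q+2}(\mathfrak o/2^r)$. Thus $\tilde\Psi(y)=0$. $\square$

## 5. The symbols of the invariants

We keep the notation of section 4. Assume in addition that $\Lambda_F$ is split and basic, and that a splitting of $R_F$ is given. Then the invariants $t_i$ are defined.

**Lemma 5.** *The maps $(X_0)_*,(X_1)_*\colon F^n\to\mathrm{HH}(\Lambda_F)$ are injective and have the same image. Put $\delta=\det\big((X_1)_*^{-1}(X_0)_*\big)$. There is $M\geq1$ such that $\sigma(t_i)=\pm\{1-x_0,\delta\}$ for all positive multiples $i$ of $M$.*

Proof. Consider the families
$$E_0=(\Lambda,\ \eta\colon\Lambda\to\mathcal R^\vee\mathcal R),\qquad E_i=\gamma^iE_0$$
in $\mathcal E$. The triangle identities show that $h(E_i)=(N_i(\mathcal R),\varrho)$ for $i\ge1$.

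At either end, over $F$, omit the index $\nu$ and consider the isomorphism $\mu=X\iota Y\colon RR\to R$. Since $\iota$ is invertible, we have $\iota\otimes1=1\otimes\iota$. Therefore $\mu\otimes1=1\otimes\mu$ as maps $RRR\to RR$. This says that $\mu$ lifts to an isomorphism $E_2\to E_1$ at that end, in $\mathcal E[\frac12]$. Choose such lifts and put $\xi=[E_2,E_1,\mu]$.

For any object $\mathbf E=(E,\varphi)$, there are natural morphisms
$$\mathrm{HH}(\varphi)\colon h(\mathbf E)\to h(\Theta\mathbf E),\qquad\rho\colon h(\Theta\mathbf E)\to h(\mathbf E).\tag{5}$$
Their composites are the endomorphisms $f$ of the two objects. Over $F$ they are thus isomorphisms away from the eigenvalue 0, and $\sigma$ ignores this eigenvalue. Consequently,
$$\psi(1+a-b)=\Psi(\gamma^a\gamma'^{\,b}\xi)\qquad(a,b\geq0)$$
is a well-defined function on $\mathbb Z$. By Lemma 4, it is periodic with period $M_0$ on all of $\mathbb Z$, since $b$ is arbitrary there. Its values are killed by $2^s$, so
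$$\psi(0)+\psi(1)+\dots+\psi(i-1)=0\qquad\text{whenever }2^sM_0\text{ divides }i.\tag{6}$$

For $a\ge1$, we have $\gamma^{a-1}\xi=[E_{a+1},E_a,\mu\otimes1]$, and the isomorphism $\mu\otimes1$ is compatible with $\beta_{a+1}$ and $\beta_a$. Hence
$$\psi(a)=\sigma(t_{a+1})-\sigma(t_a)\qquad(a\ge1).\tag{7}$$

It remains to compute $\psi(0)$. We have $\gamma'\xi=[\Theta E_1,\Theta E_0,\gamma'\mu]$. By (5), away from the eigenvalue 0 its image under $\partial h$ compares $h(E_1)$ with $h(E_0)$ through the maps
$$\kappa\colon\mathrm{HH}(R)\xrightarrow{\eta}\mathrm{HH}(R^\vee RR)\xrightarrow{\mu}\mathrm{HH}(R^\vee R)\xrightarrow{\rho}\mathrm{HH}(\Lambda_F)$$
at the ends. In particular, $\kappa$ is an isomorphism onto the part of $h(E_0)$ on which $f$ is invertible.

We claim that $\kappa=X_*\beta_1$. Write $R=XY$ and $R^\vee=Y^\vee X^\vee$. The unit turns the given word $XY$ into $Y^\vee X^\vee X'Y'XY$, where $X',Y'$ are new copies of $X,Y$. Then $\mu$ contracts $Y'X$, and the counits contract $YY^\vee$ and $X'X^\vee$ cyclically.

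By the triangle identity, the unit and counit of $Y$ just move the given factor $Y$ around the circle, to the position $Y'$. There it is contracted with $X$, and this is $\beta_1$. The remaining unit and counit of $X$ form $X_*$. This proves the claim.

The underlying complex of $h(E_0)$ is the constant family $\mathrm{HH}(\Lambda_F)$, which lies in degree zero. Its endomorphism is constant on each projective line, and the two constants agree at the centre. So $h(E_0)$ is a constant family.

Therefore $(X_0)_*$ and $(X_1)_*$ are isomorphisms onto the same subspace. Comparing this constant subspace with $(F^n,1)$ through their inverses gives the function supported at $1$ with value $\delta^{\pm1}$. Thus
$$\psi(0)=\sigma(t_1)\mp\{1-x_0,\delta\}.$$
Together with (6) and (7), this proves the lemma. $\square$

An $\mathfrak o$-form of $A$ may have a reduction of infinite global dimension. To apply Lemma 5, we therefore enlarge $A$.

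**Lemma 6.** *Let $A$ be split and basic over $F$. There is an $\mathfrak o$-algebra $\Lambda$, free of finite rank and perfect over $\Lambda^e$, such that $\Lambda_F$ is split and basic and $A=e\Lambda_Fe$ for an idempotent $e$. The idempotents $e_1,\dots,e_n$ lie in $\Lambda$.*

Proof. Rescaling a basis of $J$ adapted to the idempotents, we obtain an order $A_{\mathfrak o}=\mathfrak o^n\oplus J_{\mathfrak o}$. Put $I_l=J^l\cap A_{\mathfrak o}$ for $l>0$ and $I_l=A_{\mathfrak o}$ for $l\le0$. Choose $r$ with $J^r=0$. Let
$$\Lambda=\big(I_{a-b}/I_a\big)_{1\le a,b\le r},$$
with matrix multiplication. The entries are free over $\mathfrak o$, and the corner $(r,r)$ is $A_{\mathfrak o}$.

Tensor with $F$ or with the residue field. The resulting algebra is split and basic. Its radical consists of the off-diagonal entries together with $I_1/I_a$ on the diagonal, and its simple modules are indexed by the pairs $(a,j)$.

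The column $b-1$ embeds into the column $b$, where the column $0$ is zero. The cokernel has the component $I_{a-b}/I_{a-b+1}$ in row $a$. Its $j$-th summand has projective dimension at most one. The composition factors of this summand are the simple module $(b,j)$, once, and simple modules $(a,l)$ with $a>b$. By descending induction on $b$, all simple modules have finite projective dimension.

The reduction of $\Lambda$ is thus split of finite global dimension, so its minimal bimodule resolution is finite. This resolution is the reduction of the minimal $\Lambda^e$-resolution of $\Lambda$. Hence $\Lambda$ is perfect over $\Lambda^e$. $\square$

**Proof of Proposition 2.** Take $\Lambda$ and $e$ from Lemma 6. Replace the binary complex $R$ of the introduction by
$$\Lambda_Fe\otimes_AR\otimes_Ae\Lambda_F.$$
Its terms are projective bimodules. It has the splitting $(B_\nu,\ \Lambda_FeX_\nu,\ Y_\nu e\Lambda_F)$, and its cyclic tensor powers and invariants $t_i$ are the same as before.

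Multiplying both differentials by the same power of 2 gives an isomorphic binary complex. So we may assume that it is defined over $\Lambda$.

At both ends, the left factor of the splitting is $\Lambda_Fe$. Both maps $(X_\nu)_*$ therefore send $e_j$ to the class of $e_j$. Thus $\delta=1$, and Lemma 5 gives $\sigma(t_i)=0$.

Now regard the same binary complex as one of $\Lambda^{\rm op}$-bimodules. This reverses the order of the tensor factors. The cyclic tensor powers and the bases of their homology remain the same, but $\varrho$ is replaced by $\varrho^{-1}$. So the invariants are the $t_i^-$.

The two factors of the splitting are now exchanged, and we need the Euler classes of the right modules $e_jY_\nu e\Lambda_F$. For $\nu=1$, this is the class of $e_j$. For $\nu=0$, the complex $e_jH$ resolves the $j$-th simple right $A$-module, so the Euler class is $\sum_l(C^{-1})_{jl}\,e_l$.

Thus $\delta=\varepsilon^{-1}=\varepsilon$. Lemma 5 gives $\sigma(t_i^-)=\{1-x_0,\varepsilon\}$, the sign being irrelevant since $\varepsilon^2=1$. Take a common multiple of the two numbers $M$. $\square$

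## 6. The Cartan determinant

**Proof of the Theorem.** The structure constants of $A$ lie in a finitely generated subfield. Neither the global dimension nor the Cartan matrix of a split algebra changes under field extension. So we may assume that $k$ is finitely generated over $\mathbb Q$.

Choose embeddings $\alpha,\alpha'\colon\bar k\to\bar{\mathbb Q}_2$ such that
$$\alpha'(\zeta)=\alpha(\zeta)^{-1}\qquad\text{for all roots of unity }\zeta.$$
They exist on the maximal cyclotomic field, and they extend to $\bar k$ because $\bar{\mathbb Q}_2$ has infinite transcendence degree. The fields $\alpha(k)$ and $\alpha'(k)$ lie in a finite extension $F_0$ of $\mathbb Q_2$.

The extension $F_0(\mu_{2^\infty})/F_0$ is infinite and has finite residue degree. Hence for large $s$ the field $F=F_0(\mu_{2^s})$ has the ramified quadratic extension
$$F(\mu_{2^{s+1}})=F\big((-1)^{1/2^s}\big).$$
By local class field theory, some unit of $F$ is not a norm from this extension. Roots of unity of odd order are norms, so we may take the unit to be of the form $1-x_0$, with $x_0$ in the maximal ideal. The Hilbert symbol of order $2^s$ is non-trivial on the pair $(1-x_0,-1)$ [Se, XIV]. Therefore
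$$\{1-x_0,-1\}\ne0\qquad\text{in }K_2(F)/2^s.\tag{8}$$

Apply Proposition 2 to $A\otimes_{k,\alpha'}F$ and to $A\otimes_{k,\alpha}F$. Choose $i$ divisible by $2^{s+2}$ and by both numbers $M$. Let $t'$ be the function $t_i$ of the first algebra, and let $t''$ be the function $t_i^-$ of the second. Then
$$\sigma(t't'')=\{1-x_0,\varepsilon\}.$$
At the eigenvalue $\alpha'(\zeta)=\alpha(\zeta)^{-1}$, the function $t't''$ has the value
$$\alpha'\big(t_i(\zeta)\big)\cdot\alpha\big(t_i(\zeta)\big).$$
By Proposition 1, this value is $1$ for $\zeta\ne1$. For $\zeta=1$ it is $\big(\alpha'(\lambda)\alpha(\lambda)\big)^{i/4}$, which is a $2^s$-th power in $F$. Hence $\sigma(t't'')=0$, and (8) shows that $\varepsilon\ne-1$. $\square$

**Proof of the Corollary.** We may restrict to basic algebras. Only finitely many matrices $C$ with $\det C=-1$ can then occur in dimension at most $d$. Fix one of them.

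The associative multiplications on $S\oplus J$ with this Cartan matrix, for which $J$ is a nilpotent ideal, form a scheme of finite type over $\mathbb Z$. The groups $\operatorname{Tor}_q(S,S)$ are computed by the bar complex, so their vanishing is an open condition. The algebras of finite global dimension thus form an open subscheme.

By the Theorem, this subscheme has no point of characteristic zero. Its image in $\operatorname{Spec}\mathbb Z$ is constructible and misses the generic point, so it is finite. $\square$
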